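# Every finite complex has the n-type of a compact complex manifold

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every finite connected CW complex $K$ and every $n$, we construct a compact complex manifold $X$ and an $n$-connected map $X\to K$. Thus no homotopy-theoretic restriction in a fixed range of degrees holds for all compact complex manifolds. The proof combines a Kan–Thurston construction for hyperbolic groups, domains of discontinuity of Anosov representations, a holomorphic substitute for the plus construction, and the Calabi–Eckmann construction.

## 1. Introduction

Hopf manifolds and Calabi–Eckmann manifolds [CE] show that compact complex manifolds can have topology that is impossible for Kähler manifolds. Their generalizations, including the products of circle bundles of Sankaran and Thakur [ST], address the question of how large this class is. Which homotopy types and cohomology rings occur? See [St] for a survey of such realization problems.

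The best general results known to me are the following.

* Taubes [Ta] proved that every finitely presented group is the fundamental group of a compact complex threefold. Panov and Petrunin [PP] gave another proof.
* Bosio and Meersseman [BM] proved that the cohomology of compact complex manifolds can contain arbitrary torsion.
* Atiyah and Hirzebruch [AH], following Serre, realized the $n$-type of $BG\times\mathbb{CP}^\infty$ by a projective manifold for every finite group $G$.

Recent constructions put complex structures on $S^6$ [AC, En] and on various products with $S^4$ [GTY]. Arbitrary homotopy types are realized by noncompact complex manifolds, even by Oka manifolds [GKW]. None of these results prescribes an arbitrary cohomology ring or arbitrary higher Postnikov invariants on a compact complex manifold.

A map is *$n$-connected* if it is bijective on $\pi_i$ for $i<n$ and surjective on $\pi_n$.

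**Theorem A.** *Let $K$ be a finite connected CW complex and let $n\ge 2$. For every sufficiently large $m$ there are a compact connected complex manifold $X$ of dimension $m$ and an $n$-connected map $X\to K$. Moreover, $X$ can be chosen so that $TX$ is trivial as a smooth complex vector bundle.*

**Corollary B.**

1. *Every finite connected CW complex is a homotopy retract of a compact complex manifold.*
2. *In any fixed range of degrees, the homotopy groups, Postnikov invariants, integral cohomology ring, Steenrod operations and Massey products of any finite connected complex are simultaneously those of a compact complex manifold.*
3. *Let $M$ be a closed connected stably parallelizable manifold. For every $n$, some $M\times\mathbb R^k$ is diffeomorphic to an open subset of a compact complex manifold, with $n$-connected inclusion.*

The proof gives no bound on $m$, whereas Taubes obtains $m=3$ for fundamental groups. It does not settle Yau's problem of putting a complex structure on a given closed almost complex manifold.

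**Plan.** Let $G$ be a group with an automorphism $a$ satisfying $a^2=1$, and let $G^a$ be the fixed subgroup. Define the *open book*
$$
\operatorname{Ob}(G,a)=\operatorname{hocolim}\big(B(G\rtimes_a\mathbb Z)\longleftarrow B(G^a\times\mathbb Z)\longrightarrow BG^a\big).
$$
This is the mapping torus of $a$, with $BG^a\times S^1$ filled in by $BG^a\times D^2$. Let $\mathscr S$ be the class of word-hyperbolic, virtually compact special groups. Torsion is allowed. Sections 3–5 prove the following.

**Theorem C.** *For every $K$ and $n$ as above, there are an infinite group $G\in\mathscr S$, an involution $a$ of $G$, and an $n$-connected map $\operatorname{Ob}(G,a)\to K$.*

Sections 6–7 realize the $n$-type of any such open book by a compact complex manifold.

Several ideas come from earlier work. The simplex-by-simplex scheme is that of Kan–Thurston [KT] and Maunder [Ma]. Hyperbolization by finite groups goes back to Januszkiewicz–Świątkowski [JS]. Killing a fundamental group by torsion with fixed points appears in [Le, PP]. Complex manifolds arising from Anosov representations were studied in [DS].

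## 2. Results used

Fix $n\geq2$. Homology has integer coefficients. A space or group is *$n$-acyclic* if its reduced homology vanishes in degrees $\le n$.

A simplicial complex is *7-large* if it is flag and has no induced cycle of length 4, 5 or 6.

**(F1)** [JS, §1, Theorems 2.1 and 4.1]. Let $N$ be a finite-dimensional, simply connected simplicial complex with 7-large vertex links. Then $N$ is 7-large and contractible, and its 1-skeleton is Gromov hyperbolic. Every embedded cycle bounds a simplicial disc mapped nondegenerately to $N$. In such a disc with fewest triangles, interior vertices have degree at least 7.

**(F2)** Let $\Gamma\in\mathscr S$.

* Quasiconvex subgroups of $\Gamma$ are separable [HW]. In particular, $\Gamma$ is residually finite.
* Let $H<\Gamma$ be quasiconvex and almost malnormal. There is a finite-index subgroup $\dot H<H$ such that $\Gamma/\langle\!\langle H'\rangle\!\rangle\in\mathscr S$ for every finite-index $H'\lhd H$ contained in $\dot H$. This is Wise's malnormal special quotient theorem [Wi, AGM].

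The class $\mathscr S$ is closed under amalgamation over finite subgroups [Wi, AGM]. It contains all hyperbolic groups that act properly and cocompactly on CAT(0) cube complexes [Ag].

**(F3)** [DFWZ]. Every infinite $\Gamma\in\mathscr S$ has a *projective Anosov* representation $\rho:\Gamma\to SL(V)$. This means that the ratio of the two largest singular values of $\rho(\gamma)$ grows at least exponentially in the word length of $\gamma$. Such a representation has continuous equivariant limit maps, assigning to $x\in\partial\Gamma$ a line and a hyperplane $\xi(x)\subset\eta(x)\subset V$. We complexify $V$.

**(F4)** [KLP; see also GW, §10.2]. A projective Anosov subgroup acts properly discontinuously and cocompactly on the following open set of complete flags in $V$:
$$
\{F_\bullet:\text{ there are no }x,k\text{ with }\xi(x)\subset F_k\subset\eta(x)\}.
$$
This is the main theorem of [KLP] for a particular balanced thickening. Indeed, the position of $F_\bullet$ relative to $\xi\subset\eta$ is the pair of distinct integers $i=\min\{k:\xi\subset F_k\}$ and $j=\min\{k:F_k\not\subset\eta\}$. The condition $i<j$ is closed, and the longest Weyl element exchanges it with its complement.

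We also need a fact about symmetric groups. Let $W_m$ denote either the sequence $\Sigma_m$ or the sequence $\Sigma_m\times(\mathbb Z/2\wr\Sigma_m)$. Using block sums, define
$$
\mu_k:W_m\times W_l\to W_{m+kl},\qquad \mu_k(g,h)=g\oplus h\oplus\dots\oplus h .
$$

**Lemma 2.1.** *There is $r\ge5$ such that, for all $m\ge r$:*

1. *The stabilization $W_m\to W_{m+1}$ is an isomorphism on $H_{\le n}$.*
2. *For each $l$ and all sufficiently divisible $k$, the homomorphisms $\mu_k$ and $(g,h)\mapsto g\oplus1$ agree on $H_{\le n}$.*

*Proof.* Part 1 is homological stability for symmetric groups and wreath products [HaW, Proposition 1.6].

By the Barratt–Priddy–Quillen–Segal theorem [Se], $BW_\infty^+$ is $Q_0S^0$ or $Q_0S^0\times Q_0(\mathbb{RP}^\infty_+)$. This is a connected infinite loop space with finite homotopy groups, whose addition is induced by block sum. Hence the restriction of $BW_l\to BW_\infty^+$ to a finite $(n+1)$-skeleton has finite order. For part 2, take $k$ divisible by this order. ∎

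Fix this $r$ from now on.

## 3. Attaching cells to hyperbolic groups

### Large posets

Topological terms applied to a poset $\mathcal X$ refer to its order complex $|\mathcal X|$. The *closed cell* of $x$ is $\bar x=\{y:y\le x\}$. We say that $\mathcal X$ *has meets* if every nonempty intersection $\bar x\cap\bar y$ is a closed cell, written $\overline{x\wedge y}$.

The *nerve* $N(\mathcal X)$ has vertex set $\mathcal X$. Its simplices are the finite subsets having a common lower bound. If $\mathcal X$ has meets, then $N(\mathcal X)\simeq|\mathcal X|$ by the nerve theorem. All nerves below are finite-dimensional and locally finite.

Call $\mathcal X$ *large* if it has meets and $N(\mathcal X)$ is 7-large. Lower sets of large posets are large, and so are disjoint unions of large posets. Adding a greatest element preserves largeness, since it cones off the nerve.

**Lemma 3.1.** *Suppose that $\mathcal X$ is simply connected, has meets, and has large closed cells. Then $\mathcal X$ is large and contractible, and its nerve is hyperbolic.*

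*Proof.* A set of neighbours $y_i$ of $x$ spans a simplex in the link of $x$ exactly when the elements $x\wedge y_i$ span a simplex of $N(\bar x)$. So the link is flag.

Two vertices with the same image under $y\mapsto x\wedge y$ have the same closed neighbourhood in the link. They therefore cannot both lie on an induced cycle of length at least 4. Such a cycle thus maps to an induced cycle of the same length in $N(\bar x)$. Hence the link is 7-large, and (F1) applies. ∎

### Models

Let $Q$ be a finite connected poset with meets. A *model* over $Q$ consists of a group $\Gamma\in\mathscr S$, a simply connected large poset $\mathcal X$ on which $\Gamma$ acts with finite stabilizers, and a surjection $\pi:\mathcal X\to Q$ such that:

* the fibres of $\pi$ are the $\Gamma$-orbits;
* for each $x$, the map $\pi$ restricts to an isomorphism $\mathcal X_{\ge x}\to Q_{\ge\pi x}$.

It follows that $\Gamma_x\subset\Gamma_y$ whenever $x\le y$, and that closed cells are finite. We get *local groups* $\Gamma_q$ for $q\in Q$, with inclusions $\Gamma_q\to\Gamma_{q'}$ for $q\le q'$, defined up to conjugation.

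For a subposet $I\subset Q$, put
$$B(I)=|\pi^{-1}I|\times_\Gamma E\Gamma .$$
Then $B(Q)\simeq B\Gamma$, and $B(\cdot)$ preserves unions and intersections of lower sets. The equivariant homology spectral sequence [Br, VII.7] is
$$
E^1_{ij}=\bigoplus_{q_0<\dots<q_i\ \text{in }I}H_j(\Gamma_{q_0})\ \Longrightarrow\ H_{i+j}(B(I)).\tag{1}
$$
If $I$ is connected, the quotient of $\pi_1B(I)$ by the normal closure of the local groups is $\pi_1|I|$.

For the rest of this section, fix a model over $Q$. Let $Q'=Q\cup\{u\}$ be a poset with meets in which $u$ is maximal and $L=Q'_{<u}$ is nonempty and connected. The group $\Gamma$ permutes the components of $\pi^{-1}L$ transitively. Let $Z$ be one of them, and let $H$ be its stabilizer.

**Lemma 3.2.** *The poset $Z$ is simply connected, and every nonempty intersection $\bar c\cap Z$, for $c\in\mathcal X$, is a closed cell.*

*Proof.* We use the local convexity argument of [JS]. The set $L\cap\overline{\pi c}$ is empty or equals $\bar q$ for some $q$. Each $x\le c$ over $\bar q$ lies below a unique element over $q$, and that element is $\le c$. Hence $\bar c\cap Z$ is a disjoint union of closed cells.

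Let $N_Z$ have as vertices the pairs $(c,z)$, where $\bar z$ is one of these cells. Vertices span a simplex when their second coordinates have a common lower bound. By the nerve theorem, $N_Z\simeq|Z|$. Let $f:\widetilde N_Z\to N(\mathcal X)$ be the map on the universal cover induced by $(c,z)\mapsto c$. Both assertions follow if $f$ is injective on vertices.

Let $p$ lie over $(c,z)$. Since $\mathcal X$ has meets, $f$ maps the vertices of the closed star of $p$ bijectively onto $\{c':\bar c'\cap\bar z\ne\emptyset\}$. Two further properties follow.

(a) If two neighbours of $p$ have adjacent images, they are adjacent. This holds because $N(\mathcal X)$ is flag.

(b) If two distinct neighbours of $p$ have nonadjacent images $c',c''$, then every common neighbour $w$ of $c',c''$ lifts to the closed star of $p$. Otherwise $z,c',w,c''$ would be an induced 4-cycle.

Suppose that $f$ is not injective. Take a shortest edge path $p_0,\dots,p_m$ with distinct endpoints having the same image. Then $m\ge3$, and its image is an embedded cycle. Among all such shortest paths and all discs filling their images, choose a pair with fewest triangles.

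Let $t(v)$ be the number of triangles at a vertex $v$ of the disc. The Gauss–Bonnet formula is
$$\sum_{v\text{ interior}}(6-t(v))+\sum_{v\text{ boundary}}(3-t(v))=6 .$$
By (F1), some $p_i$ with $0<i<m$ has $t(p_i)\le2$. By (a) and minimality of $m$, the images of $p_{i-1}$ and $p_{i+1}$ are not adjacent. So there are exactly two triangles at $p_i$, sharing an edge $[p_i,w]$.

By (b) and (a), we can replace $p_i$ by a lift of the image of $w$. The new path is again shortest, so its image is embedded. Thus $w$ is interior to the disc. Removing the two triangles gives a smaller disc, a contradiction. ∎

**Lemma 3.3.** *The subgroup $H$ is quasiconvex and almost malnormal in $\Gamma$.*

*Proof.* Glue copies of $\mathcal X$ along translates of $Z$, following the Bass–Serre tree of the double $\Gamma*_H\Gamma$. The resulting poset is simply connected and has large closed cells. It also has meets: two closed cells not lying in one copy can meet only inside one translate of $Z$, where Lemma 3.2 applies. The double acts properly and cocompactly, so it is hyperbolic by Lemma 3.1.

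The fixed subgroup of the involution $g\mapsto\bar g$ exchanging the factors is $H$. Centralizers in hyperbolic groups are quasiconvex [BH, III.Γ]. Applying this in $(\Gamma*_H\Gamma)\rtimes\mathbb Z/2$ shows that $H$ is undistorted in the double. Hence it is undistorted, and so quasiconvex, in $\Gamma$.

Suppose that $g\in\Gamma\setminus H$ and that $H\cap gHg^{-1}$ is infinite. This intersection contains an element $h$ of infinite order, and $h$ commutes with $g\bar g^{-1}$. On the Bass–Serre tree, $h$ is elliptic and $g\bar g^{-1}$ is hyperbolic. They therefore generate $\mathbb Z^2$, which is impossible. ∎

**Proposition 3.4.** *There is a finite-index subgroup $\Lambda_0<\Gamma$ with the following property. Let $\Lambda\lhd\Gamma$ have finite index and lie in $\Lambda_0$. Let $\psi:H\to A$ be a homomorphism to a finite group, with kernel $H\cap\Lambda$. Then the pushout $\Gamma'$ of $\Gamma\leftarrow H\to A$ has a model over $Q'$. The local groups and inclusions over $Q$ are unchanged. The local group at $u$ is $A$, and the inclusions into it are restrictions of $\psi$.*

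*Proof.* By (F2) and Lemma 3.3, we can choose a finite-index normal subgroup $\Lambda_0$ such that:

1. its nontrivial elements move every vertex of $N(\mathcal X)$ a distance at least 7;
2. $H\cap\Lambda_0\subset\dot H$;
3. no closed cell meets two distinct $\Lambda_0$-translates of $Z$.

For condition 3, the elements $g\notin H$ for which $Z$ and $gZ$ meet a common closed cell form finitely many double cosets $Hg_iH$. Separability lets us arrange that $g_i\notin H\Lambda_0$.

Put $R=\langle\!\langle H\cap\Lambda\rangle\!\rangle\subset\Lambda$. Then $\Gamma/R\in\mathscr S$ and $H\cap R=H\cap\Lambda$. By condition 1, the group $R$ acts freely and $\mathcal X/R$ has meets. Also, cliques and cycles of length at most 6 in its nerve lift to $N(\mathcal X)$. So $\mathcal X/R$ is large.

The components over $L$ in $\mathcal X/R$ are finite, with stabilizers conjugate to $\bar H=H/(H\cap\Lambda)$. Add a new element above each component, and call the result $\mathcal X^+$. Its closed cells are large. It has meets by condition 3 and Lemma 3.2. It is simply connected, because $\pi_1(\mathcal X/R)=R$ is normally generated by loops in the components just coned off.

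Finally, $\Gamma'=(\Gamma/R)*_{\bar H}A$ belongs to $\mathscr S$. Glue copies of $\mathcal X^+$ at the new elements, following the Bass–Serre tree of this amalgam. The result is simply connected and has meets. Below each new element lies a disjoint union of $[A:\bar H]$ large posets, so its closed cell is large. By Lemma 3.1, this is the required model. ∎

Finite-index subgroups of $H$ are separable in $\Gamma$. We can therefore also require $H\cap\Lambda$ to lie in any given finite-index subgroup of $H$.

## 4. A hyperbolic Kan–Thurston construction

We may assume that $K$ is a simplicial complex. We first construct a poset, and then a model over it.

### The poset

Let $S$ be a lower set, possibly empty, in a finite poset with meets. Its *cone* $C(S)$ is obtained from $S$ by adding:

* a minimal element $v$;
* an element $e_x$ above $v$ and $x$, for each minimal $x\in S$;
* an element $o>v$;
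* an element $s^*$ above $s$ and $o$, for each $s\in S$, with $s^*\le t^*$ when $s\le t$, and with $e_x<x^*$.

We take the transitive closure of these relations. Write $S^*=\{o\}\cup\{s^*:s\in S\}$.

The *cap* $\Delta$ starts with the face poset of a heptagon $p$, with vertices $x_i$ and edges $f_i=[x_i,x_{i+1}]$, for $i\in\mathbb Z/7$. Add elements
$$y_i>x_i,\qquad z_i>y_i,\ y_{i+1},\ f_i .$$
Attach $\Delta$ to $C(S)$ by identifying $x_1=v$ and $y_1=o$.

Both operations preserve meets in the ambient poset. For the cone, $s^*\wedge t^*$ is $(s\wedge t)^*$ or $o$. For an old element $q$, we have $q\wedge s^*=q\wedge s$. The cell $\bar e_x$ meets any closed cell not containing it in at most one point. For the cap, $z_i\wedge z_{i+1}=y_{i+1}$, $z_i\wedge p=f_i$, and $\Delta\cap C(S)=\bar o$. The remaining cases are immediate.

By induction on the dimension of a simplex $\sigma$ of $K$, define
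$$
T(\sigma)=C\Big(\bigcup_{\tau\subsetneq\sigma}T(\tau)\Big)\cup\Delta ,
$$
using new elements for each $\sigma$. Then $T(\sigma)\cap T(\tau)=T(\sigma\cap\tau)$, where $T(\emptyset)=\emptyset$. Finally add one more cone, without a cap, on each $T(\sigma)$:
$$
Q=\bigcup_\sigma C(T(\sigma)).
$$

### The model

**Proposition 4.1.** *There is a model over $Q$ with the following properties.*

1. *In each cone, $\Gamma_o=\Sigma_r$ and all local groups over $S^*$ are symmetric groups. The inclusions between them are isomorphisms on $H_{\le n}$.*
2. *In each cap, the local groups of $x_i,f_i,p$ are trivial. On $H_j$ for $1\le j\le n$, the inclusion $\Gamma_{y_i}\to\Gamma_{z_i}$ is an isomorphism and the inclusion $\Gamma_{y_{i+1}}\to\Gamma_{z_i}$ is zero.*

*Proof.* The elements of types $v,e_x,x_i,f_i,p$ form a lower set. It is the face poset of a connected 2-complex that collapses to a graph. Its universal cover has meets, and its closed cells are points, edges and heptagons, all of which are large. This gives a model with free $\Gamma$ and trivial local groups.

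Add the remaining elements one at a time, using Proposition 3.4. Treat the cones and caps in their order of construction, and use increasing order within each. At every step the set below the new element is nonempty and connected.

For $o$ and $y_i$, the group $H$ is trivial. Take $A=\Sigma_r$.

While constructing a cone, we maintain a homomorphism $\theta:\Gamma\to\Sigma_m$, with $m\ge r$. We require its restriction to each local group already constructed over $S^*$ to be an isomorphism on $H_{\le n}$. Just after adding $o$, take the projection onto the new free factor $\Sigma_r$.

To add $s^*$, choose $\Lambda\subset\Lambda_0\cap\ker\theta$. Let $\lambda:\Gamma\to\Sigma_l$ be the action on $\Gamma/\Lambda$, and put
$$
\psi=\mu_k\circ(\theta,\lambda):\Gamma\to A=\Sigma_{m+kl},\tag{2}
$$
with $k\geq1$ as in Lemma 2.1. Its kernel is $\Lambda$, and on $H_{\le n}$ it agrees with $\theta$ followed by stabilization. Apply Proposition 3.4 to $\psi|_H$. Then $\psi$ and $\mathrm{id}_A$ define the next $\theta$ on the pushout. This proves part 1.

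For $z_i$, the order complex of $L$ is the path $y_i,x_i,f_i,x_{i+1},y_{i+1}$. By Lemma 3.2, $|Z|$ is a tree. Hence $H=\Gamma_{y_i}*\Gamma_{y_{i+1}}$. Let $\theta:H\to\Sigma_r$ be the identity on the first factor and trivial on the second. Choose $\Lambda$ with $H\cap\Lambda\subset\ker\theta$, and define $\psi$ on $H$ by (2). Lemma 2.1 gives part 2. ∎

Fix this model, with group $\Gamma$.

**Lemma 4.2.**

1. *For each cone, $B\Gamma_o\to B(C(S))$ is an isomorphism on $H_{\le n}$, and $\Gamma_o$ normally generates $\pi_1B(C(S))$.*
2. *Each $B(T(\sigma))$ is $n$-acyclic.*

*Proof.* Every element of $C(S)$ has a least element of $S^*$ above it. This defines an order-preserving retraction, which lifts equivariantly to $\pi^{-1}C(S)$. Hence $B(C(S))\simeq B(S^*)$.

The poset $S^*$ has least element $o$, and the coefficient systems in (1) are constant on it for $j\le n$. This proves the homology assertion in part 1.

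The image of $\Gamma_o$ in each symmetric group $\Gamma_{s^*}$ surjects on $H_1$. It therefore contains an odd permutation and normally generates $\Gamma_{s^*}$. Every local group of $C(S)$ lies in a local group of $S^*$, and $|C(S)|$ is contractible. This proves normal generation.

Now apply (1) to $\Delta$. The poset $\Delta$ is contractible, as the retraction $q\mapsto q\wedge p$ shows. For $1\le j\le n$, the only chains of positive length that contribute are $y_i<z_i$ and $y_i<z_{i-1}$. The differential maps the summand of $y_i<z_{i-1}$ isomorphically to that of $y_i$. Modulo these, it maps the summand of $y_i<z_i$ isomorphically to that of $z_i$. So $B(\Delta)$ is $n$-acyclic.

Finally, $B(C(S)\cap\Delta)\simeq B\Gamma_o$. Part 2 follows from part 1 and Mayer–Vietoris. ∎

## 5. The plus construction as an open book

The pieces $B(T(\sigma))$ have the desired homology, but large fundamental groups. We now kill those groups.

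Three properties of $\operatorname{Ob}$ follow from its definition, van Kampen's theorem and the Wang sequence.

* If $a$ is trivial, then $\operatorname{Ob}(G,a)\simeq BG$.
* In general, $\pi_1\operatorname{Ob}(G,a)=G/\langle\!\langle g^{-1}a(g):g\in G\rangle\!\rangle$.
* If $G$ and $G^a$ are $n$-acyclic, so is $\operatorname{Ob}(G,a)$. Indeed, $B(G^a\times\mathbb Z)\to B(G\rtimes\mathbb Z)$ is then an isomorphism on $H_{\le n}$.

Call an $a$-invariant subgroup *good* if each of its $a$-invariant left cosets contains a fixed element. This relation is transitive.

**Lemma 5.1.** *Let $a$ act on $G=G_1*_{G_0}G_2$, preserving each $G_i$. Suppose that $G_0$ is good in $G_1$ and in $G_2$. Then $G_1$ and $G_2$ are good in $G$, and*
$$G^a=G_1^a*_{G_0^a}G_2^a .$$
*Moreover, $\operatorname{Ob}(G,a)$ is the homotopy pushout of the spaces $\operatorname{Ob}(G_i,a)$.*

*Proof.* The fixed set of $a$ in the Bass–Serre tree is a subtree containing the base edge. By goodness, $G_i^a$ acts transitively on the fixed edges at the base vertex $G_i$. Induction on distance shows that $G^a$ acts transitively on all fixed edges. This proves the first two assertions. The last follows because homotopy colimits commute. ∎

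**Proposition 5.2.** *There is a group $P\in\mathscr S$ with an involution $a$ and a good subgroup $F\cong\Sigma_r$, fixed pointwise by $a$, such that $\operatorname{Ob}(P,a)$ is $n$-connected.*

*Proof.* Let $A=\Sigma_{3r}$. Let $a$ act by conjugation by a product $t$ of $r$ disjoint transpositions. Then $A^a=\Sigma_r\times(\mathbb Z/2\wr\Sigma_r)$. Put $\hat A=\Sigma_{3r(k+1)}$, with $a$ acting by conjugation by $\hat t=\mu_k(t,t)$. Choose $k>3r$ so that Lemma 2.1 applies to both
$$
\mu_k:A\times A\to\hat A\qquad\text{and}\qquad \mu_k:A^a\times A^a\to\hat A^a .
$$

Let $\mathcal A$ be the graph product of seven copies $A_i$ of $A$ over the 7-cycle. That is, take their free product and make $A_i$ commute with $A_{i+1}$. This group acts properly and cocompactly on a building of right-angled hyperbolic heptagons, whose square subdivision is CAT(0). So $\mathcal A\in\mathscr S$.

For each $i$, amalgamate a copy $\hat A_i$ of $\hat A$ along $\mu_k:A_i\times A_{i+1}\to\hat A_i$. Call the result $P$. Then $P\in\mathscr S$, and $a$ acts on $P$. Let $F\subset A_1$ be the group of permutations of the $r$ fixed points of $t$.

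*The fixed subgroup.* Reduced words in a graph product are unique up to shuffling commuting syllables [Gr]. Thus $\mathcal A^a$ is the graph product of the groups $A_i^a$. Also, every coset of $A_i$ or of $A_i\times A_{i+1}$ has a unique shortest representative. So these subgroups are good in $\mathcal A$.

Next, $\mu_k(A\times A)$ is good in $\hat A$. If the coset of $g$ is invariant, then $g^{-1}\hat tg=\mu_k(t_1,t_2)$, where $t_i$ is a product of $c_i$ disjoint transpositions. Counting transpositions gives $c_1+kc_2=r+kr$, and hence $c_1=c_2=r$. So $(t_1,t_2)$ is conjugate to $(t,t)$ in $A\times A$. The coset therefore contains an element commuting with $\hat t$.

Similarly, $F$ is good in $A_1$: if $ft$ is conjugate to $t$ and $f\in F$, then $f=1$ by counting moved points. Repeated use of Lemma 5.1 now shows that $F$ is good in $P$. It also shows that $P^a$ is obtained by the same construction as $P$, from $A^a$ and $\hat A^a$.

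*Homology.* The union of the spaces $BA_i\times BA_{i+1}$ in $\prod BA_i$ is a classifying space for $\mathcal A$ [Da]. Thus $BP$ is obtained from $\bigvee B\hat A_i$ by gluing the two copies of each $BA_i$. This gives a long exact sequence
$$
\cdots\to\bigoplus_i\tilde H_j(A_i)\to\bigoplus_i\tilde H_j(\hat A_i)\to\tilde H_j(P)\to\cdots .
$$
For $j\le n$, the inclusion $A_i\to\hat A_i$ is an isomorphism on $\tilde H_j$, and $A_i\to\hat A_{i-1}$ is zero. So $P$ is $n$-acyclic. The same argument applies to $P^a$. Hence $\operatorname{Ob}(P,a)$ is $n$-acyclic.

*Fundamental group.* The relations $g=a(g)$ kill the alternating subgroup of each $\hat A_i$. Since $A_{i+1}\to\hat A_i$ is zero on $H_1$, they kill every $A_{i+1}$. Since $A_i\to\hat A_i$ is onto on $H_1$, they then kill every $\hat A_i$. Thus $\operatorname{Ob}(P,a)$ is simply connected, and the Hurewicz theorem finishes the proof. ∎

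**Proof of Theorem C.** For each simplex $\sigma$, let $F_\sigma\cong\Sigma_r$ be the local group at $o$ in the uncapped cone $C(T(\sigma))$. Amalgamate a copy of $P$ to $\Gamma$ along each $F_\sigma=F$. This gives an infinite group $G\in\mathscr S$. Let $a$ act trivially on $\Gamma$ and as above on each copy of $P$.

By Lemma 5.1, $\operatorname{Ob}(G,a)$ is obtained from $B(Q)$ by attaching a copy of $\operatorname{Ob}(P,a)$ along each $BF_\sigma$, using mapping cylinders. Put
$$
R_\sigma=B(C(T(\sigma)))\cup_{BF_\sigma}\operatorname{Ob}(P,a),\qquad O_\sigma=\bigcup_{\tau\subseteq\sigma}R_\tau .
$$
By Lemma 4.2(1) and Proposition 5.2, each $R_\sigma$ is simply connected and $n$-acyclic. The space $O_\sigma$ is obtained from $R_\sigma$ by attaching the other $R_\tau$ along the $n$-acyclic spaces $B(T(\tau))$. So $O_\sigma$ is also simply connected and $n$-acyclic, and hence $n$-connected.

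The subcomplexes $O_\sigma$ cover $\operatorname{Ob}(G,a)$, and $O_\sigma\cap O_\tau=O_{\sigma\cap\tau}$. A map of diagrams that is objectwise $n$-connected induces an $n$-connected map of homotopy colimits. Therefore
$$
\operatorname{Ob}(G,a)\simeq\operatorname{hocolim}_\sigma O_\sigma\longrightarrow\operatorname{hocolim}_\sigma\{*\}\cong K
$$
is $n$-connected. ∎

## 6. Holomorphic open books

Let $G\in\mathscr S$ be infinite, with an involution $a$. By a *torus* we mean a group $(\mathbb C^*)^k$. Its actions will always be holomorphic.

We begin with an auxiliary manifold. For a complex vector space $V$ of dimension $d\le N$, and $p\geq N-d$, put
$$
\mathcal F(V,N,p)=\{(S,f):S\in \mathrm{Gr}_{N-d}(\mathbb C^p),\ f:\mathbb C^N\xrightarrow{\ \sim\ }V\oplus S\}.
$$
The map $(S,f)\mapsto f^{-1}|_V$ is a fibration over the Stiefel manifold of injections $V\to\mathbb C^N$. Its fibre is homotopy equivalent to the Stiefel manifold of injections $\mathbb C^{N-d}\to\mathbb C^p$. Hence
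$$
\mathcal F(V,N,p)\text{ is }2\min(N-d,\ p-N+d)\text{-connected}.\tag{3}
$$

**Proposition 6.1.** *There is a complex manifold $\Omega$ with commuting holomorphic actions of $G\rtimes\langle a\rangle$ and a torus $\mathbb T$ such that:*

1. *$G$ acts freely, and $G\times\mathbb T$ acts properly and cocompactly;*
2. *$\Omega$ and $\Omega^a$ are $n$-connected, and $\Omega^a$ has complex codimension greater than $n$.*

*Proof.* By (F3), choose a projective Anosov representation $\rho:G\rtimes\langle a\rangle\to SL(V)$. Adding a representation with finite image preserves the singular value condition. The kernel of $\rho$ is finite, so by residual finiteness we may assume that $\rho$ is faithful.

Put $d=\dim V$, and let $N$ be a large multiple of 4. Let $U$ and $\mathbb T$ be the upper unitriangular and diagonal subgroups of $GL_N(\mathbb C)$. Set
$$\mathcal F=\mathcal F(V,N,2N),\qquad Y=\mathcal F/U .$$
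Then $Y$ is a principal $\mathbb T$-bundle over the bundle of complete flags $F_\bullet$ in $V\oplus S$. The group $G$ acts through $\rho$.

Let $\epsilon=\operatorname{diag}(1,-1,\dots,1,-1)\in GL_N$. Let $\iota$ be a linear involution of $\mathbb C^{2N}$ with both eigenspaces of dimension $N$. Define
$$
a(S,f)=(\iota S,\ (\rho(a)\oplus\iota)f\epsilon).
$$
Since $\epsilon$ normalizes $U$ and commutes with $\mathbb T$, this gives an action of $G\rtimes\langle a\rangle$ on $Y$ commuting with $\mathbb T$.

Let $\Omega\subset Y$ be the invariant open set on which there are no $x,k$ with
$$\xi(x)\subset F_k\subset\eta(x)\oplus S .$$
For fixed $S$, the representation $\rho\oplus1$ of $G$ is projective Anosov, with limit maps $\xi$ and $\eta\oplus S$. Apply (F4) in local trivializations of $S$ over the compact Grassmannian. It shows that $G$ acts properly and cocompactly on $\Omega/\mathbb T$. Hence $G\times\mathbb T$ does so on $\Omega$.

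If $g\in G$ fixes a point of $\Omega$, then $\rho(g)\oplus1$ is unipotent and of finite order. Thus $g=1$. This proves part 1.

By (3), $Y\simeq\mathcal F$ is $n$-connected for large $N$. Splitting into eigenspaces gives
$$
\mathcal F^a=\mathcal F(V_+,N/2,N)\times\mathcal F(V_-,N/2,N),
$$
which is also $n$-connected for large $N$.

The map $\mathcal F^a\to Y^a$ is surjective. Indeed, if $a(f)=fu$ with $u\in U$, then $\epsilon u\epsilon=u^{-1}$, and $fu^{1/2}$ is fixed. So this map is a principal bundle for the contractible group $U^\epsilon$, and $Y^a$ is $n$-connected. Projection to the Grassmannian shows that its codimension is at least $N/2-d$.

It remains to pass from $Y$ to $\Omega$. Considering separately $k\le N/2$ and $k\ge N/2$, we see that $Y\setminus\Omega$ lies in the analytic set
$$
\mathcal B=\{F_{N/2}\cap V\ne0\}\ \cup\ \{F_{N/2}\to V\text{ is not surjective}\}.
$$
Both Schubert conditions have codimension $N/2-d+1$ in $Y$. On $Y^a$, the space $F_{N/2}$ is a sum of arbitrary $N/4$-planes in the two $N/2$-dimensional eigenspaces of $V\oplus S$. So $\mathcal B\cap Y^a$ has codimension at least $N/4-d+1$ in $Y^a$.

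For large $N$, general position shows that the inclusions of $Y\setminus\mathcal B$ into $\Omega$ and into $Y$ are both $(n+1)$-connected. The same holds on the fixed sets. This proves part 2. ∎

**Proposition 6.2.** *There are a connected complex manifold $E$ with a proper cocompact torus action and an $n$-connected map $E\to\operatorname{Ob}(G,a)$.*

*Proof.* Put $M=\Omega/G$. The torus $\mathbb T$ acts on $M$ properly and cocompactly, commuting with $a$. The sets $\Omega^{ga}$, for $g\in G$, are disjoint and form a locally finite family. Hence $M_0=\Omega^a/G^a$ embeds as a connected component of $M^a$.

Let $\widetilde M$ be the blow-up of $M$ along $M_0$, with exceptional divisor $D$. The involution $a$ lifts and fixes $D$ pointwise. Its natural lift to the line bundle $\mathcal O(D)$ preserves the canonical section and acts by $-1$ over $D$. Let $\tilde a$ be this lift multiplied by $-1$. Define
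$$
E=\big(\mathcal O(D)\setminus\text{zero section}\big)/\langle\tilde a\rangle .
$$
Over $D$, the involution $\tilde a$ is the identity. Away from $D$ it is $(x,w)\mapsto(ax,-w)$, which has no fixed points. Its fixed locus is thus a smooth divisor, so $E$ is a complex manifold. The torus $\mathbb T\times\mathbb C^*$ acts on $E$ properly and cocompactly.

Choose an $a$-invariant open tubular neighbourhood $\mathcal V$ of $M_0$. Let $E'$ and $E''$ be the parts of $E$ over $M\setminus M_0$ and $\mathcal V$. Writing $\pm$ for the involution $(a,-1)$, we have a commutative diagram
$$
\begin{array}{ccccc}
E'&\longleftarrow&E'\cap E''&\longrightarrow&E''\\
\downarrow&&\downarrow&&\downarrow\\
(M\times\mathbb C^*)/\pm&\longleftarrow&(\mathcal V\times\mathbb C^*)/\pm&\longrightarrow&M_0 .
\end{array}
$$
The first two vertical maps are inclusions of complements of submanifolds of complex codimension greater than $n$. They are therefore $n$-connected.

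Radial contraction in $\mathcal V$ shows that $E''$ is homotopy equivalent to its part over $D$. That part is the normal bundle of $M_0$ with its zero section removed. So the third vertical map is also $n$-connected.

The homotopy pushout of the top row is $E$. Retracting $\mathcal V$ to $M_0$ identifies the bottom row, up to homotopy, with
$$
(\Omega\times\mathbb C)/(G\rtimes\mathbb Z)\longleftarrow(\Omega^a\times\mathbb C)/(G^a\times\mathbb Z)\longrightarrow\Omega^a/G^a .
$$
Here the generator of $\mathbb Z$ acts by $(x,\zeta)\mapsto(ax,\zeta+\pi i)$. All three actions are free, and $\Omega$ and $\Omega^a$ are $n$-connected. Passing to Borel constructions therefore gives an objectwise $n$-connected map to the diagram defining $\operatorname{Ob}(G,a)$. Taking homotopy pushouts proves the proposition. ∎

## 7. Passing to compact manifolds

The next lemma is the Calabi–Eckmann construction. When $E$ is a principal $\mathbb C^*$-bundle, it is the scalar-type construction of [ST].

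**Lemma 7.1.** *Suppose that $(\mathbb C^*)^k$, with $k\geq1$, acts properly and cocompactly on a connected complex manifold $E$. Then, in every sufficiently large dimension, there is a compact complex manifold $X$ with an $n$-connected map $X\to E$. If $TE$ is stably trivial as a smooth complex bundle, then $TX$ is trivial as such a bundle.*

*Proof.* There is a smooth map $\nu:E\to\mathbb R^k$ satisfying $\nu(te)=\nu(e)+\log|t|$, where the logarithm is taken coordinatewise. For example, choose a compactly supported smooth function $\varphi\ge0$ that is nonzero on every orbit, and use Haar measure to set
$$
\nu(e)=-\frac{\int\log|t|\,\varphi(te)\,dt}{\int\varphi(te)\,dt}.
$$
The level set $\nu^{-1}(0)\cong E/\mathbb R_{>0}^k$ is compact and is homotopy equivalent to $E$.

Choose integers $m_1,\dots,m_k>n$. Let $\mathbb C^k$ act on $E\times\prod_j(\mathbb C^{m_j}\setminus0)$ by
$$
z\cdot(e,w_1,\dots,w_k)=(\exp(z)e,\ e^{iz_1}w_1,\dots,e^{iz_k}w_k).
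$$
This translates the function $(\nu,\log\|w_1\|,\dots,\log\|w_k\|)$ by $(\operatorname{Re}z,-\operatorname{Im}z)$. So the action is free and proper, and its quotient $X$ is a complex manifold diffeomorphic to
$$\nu^{-1}(0)\times\prod_jS^{2m_j-1}.$$
Projection to $E$ is $n$-connected. The dimension $\dim E+\sum(m_j-1)$ takes all sufficiently large values.

The quotient map is a principal $\mathbb C^k$-bundle, and hence a homotopy equivalence with trivial vertical tangent bundle. So $TX$ is stably trivial if $TE$ is. Finally, a stably trivial complex bundle of rank $m$ over a manifold of real dimension $2m$ is trivial. ∎

**Proof of Theorem A.** Theorem C, Proposition 6.2 and Lemma 7.1 give a compact connected complex manifold $X_0$ and $n$-connected maps
$$
X_0\to E\to\operatorname{Ob}(G,a)\to K .
$$

It remains to trivialize the tangent bundle. Choose $s>n$ and put $p=2s$. On $X_0\times\mathrm{Gr}_s(\mathbb C^p)$, with tautological bundle $S$, consider
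$$
\mathcal W=S\oplus\operatorname{End}S\oplus(T^*X_0)^{\oplus p}.
$$
Let $E_1$ be the fibre product of the frame bundle of $TX_0\oplus S$ with the complement of the zero section in $\mathcal W$. By (3), the fibres of $E_1\to X_0$ are $n$-connected.

As smooth complex bundles, $T\mathrm{Gr}_s(\mathbb C^p)\oplus\operatorname{End}S\cong(S^*)^{\oplus p}$. Thus, up to trivial summands, $TE_1$ is the pullback of
$$
(TX_0\oplus S)\ \oplus\ \big((TX_0\oplus S)^*\big)^{\oplus p}.
$$
This is trivial on the frame bundle.

Divide $E_1$ by the upper unitriangular group acting on frames. This changes neither its homotopy type nor the stable triviality of its tangent bundle. The diagonal torus, together with scalar multiplication on $\mathcal W$, acts properly and cocompactly on the quotient. Lemma 7.1 now gives $X$ in every sufficiently large dimension. ∎

**Proof of Corollary B.** An $n$-connected map to a complex of dimension at most $n$ has a homotopy section, which gives part 1. Part 2 follows by taking $n$ above the prescribed range.

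For part 3, take a sufficiently highly connected map $X\to M$ from Theorem A, with $\dim_{\mathbb R}X>2\dim M+1$. Represent a homotopy section by an embedding. Its normal bundle is stably trivial and has rank greater than $\dim M$, so it is trivial. A tubular neighbourhood is the required open set. ∎
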